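\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Cb}{C_{\mathfrak b}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title{Threshold transition and Schawlow--Townes linewidth\\ in the many-atom quantum laser equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gorini--Kossakowski--Sudarshan--Lindblad (GKSL) equation of a single-mode laser with $n$ two-level atoms, in its stationary state and at times that grow with $n$. We prove that the stationary state undergoes a phase transition as the cooperative parameter $\Cb$ crosses $1$. The photon number is of order $1$ and thermal below threshold, of order $\sqrt n$ with Risken's distribution at threshold, and of order $n$ above it. On the time scale $\sqrt n$ at threshold, and $n$ above threshold, the whole many-body semigroup reduces in trace norm to a classical diffusion. As a consequence we find the asymptotics of all the slow eigenvalues of the generator. Its spectral gap is bounded below when $\Cb<1$, is asymptotic to $\lambda_1/\sqrt n$ at threshold, and to $\mathcal D/n$ above it. The emission line is asymptotically Lorentzian, and its width $2\mathcal D/n$ is the Schawlow--Townes linewidth with the corrections of Haken and Lax. Above threshold, the stationary and spectral results hold at every pump strength in a good cavity, and for $\Cb\le\sqrt2$ in any cavity. The proofs rest on a smoothing estimate that is uniform in $n$ and on a de Finetti theorem in operator norm for Lipschitz observables.
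\end{abstract}

\section{Introduction}\label{sec:intro}

This paper derives the threshold behavior and the linewidth of a laser from a microscopic quantum master equation, with no closure assumption and no adiabatic elimination.

The laser consists of $n$ two-level atoms and a resonant mode of frequency $\omega$. Each atom is pumped at rate $\kappa_+>0$ and decays at rate $\kappa_->0$, and photons are lost at rate $2\kappa>0$. The density operator on $\ell^2(\mathbb Z_+)\otimes(\mathbb C^2)^{\otimes n}$ satisfies
\begin{equation}\label{eq:laser}
\frac{d}{dt}\rho_t=-\ii[H,\rho_t]+2\kappa\,\mathsf D[a]\rho_t+\sum_{j=1}^n\big(\kappa_-\mathsf D[\sigma_j^-]+\kappa_+\mathsf D[\sigma_j^+]\big)\rho_t ,
\end{equation}
where $\mathsf D[L]\rho=L\rho L^*-\frac12\{L^*L,\rho\}$, $g\in\mathbb R\setminus\{0\}$, and
\[
H=\omega Q+\frac{\ii g}{\sqrt n}\sum_j\big(a^\dagger\sigma_j^--a\,\sigma_j^+\big),\qquad Q=N+\frac12\sum_j\sigma_j^3,\qquad N=a^\dagger a .
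\]
This is the Dicke--Haken--Lax, or dissipative Tavis--Cummings, model \cite{Haken}. Set
\[
\gamma=\frac{\kappa_++\kappa_-}2,\qquad d=\frac{\kappa_+-\kappa_-}{\kappa_++\kappa_-},\qquad \Cb=\frac{g^2d}{\kappa\gamma}.
\]

Let $n\to\infty$ at fixed time. In the frame rotating at frequency $\omega$, the field $a/\sqrt n$ and the atomic averages of $\sigma_j^-$ and $\sigma^3_j$ then follow the Maxwell--Bloch equations
\begin{equation}\label{eq:MB}
\dot A=-\kappa A+gS,\qquad \dot S=-\gamma S+gAD,\qquad \dot D=-4g\,\Re(\bar AS)-2\gamma(D-d).
\end{equation}
Limits of this kind go back to Hepp and Lieb \cite{HL} and to Alli and Sewell \cite{AS}. See \cite{BS,CL,BLC} for later work, including Gaussian fluctuations, and \cite{AC,GLW} for recent entropy estimates for mean field GKSL equations on bounded time intervals. Fagnola and Mora \cite{FM} studied the nonlinear master equation that underlies \eqref{eq:MB}. They proved that it has a Hopf bifurcation at $\Cb=1$, and that the resulting cycle of coherent states is locally stable up to the second laser threshold.

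A mean field laser keeps its phase forever, so its line has zero width, and it is dark at threshold. The main predictions of the quantum theory of the laser concern what this approximation leaves out. The phase should diffuse, which gives the linewidth of Schawlow and Townes \cite{ST}, as corrected by Haken and Lax \cite{Haken,Lax}. At threshold the intensity should have the non-Gaussian distribution found by Risken \cite{Risken}. These predictions were obtained by linearizing Langevin equations or truncating equations for quasi-probabilities \cite{RSW,HRW}. More recently, numerical and semiclassical studies of related models have tied them to a closing of the spectral gap of the generator \cite{Min,DZH}. To our knowledge, none of them has been proved for \eqref{eq:laser}. They involve times of order $\sqrt n$, $n$ or $\infty$, which are out of reach of the limit theorems above. Moreover \eqref{eq:laser} has no explicit stationary state and no detailed balance structure, so that methods developed for all-to-all Gibbs samplers \cite{Ber} are not available. We prove these predictions.

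First, we show that for large $n$ there is a unique stationary state, and we find its photon statistics below, at and above threshold (Theorem \ref{th:stat}).

Second, we show that the slow dynamics is classical in a strong sense. At threshold and above it, the trace distance between two solutions of \eqref{eq:laser} converges to the total variation distance between the laws of two diffusions (Theorem \ref{th:diff}). Thus no observable of the $n$ atoms and the field retains any information other than the complex amplitude at threshold, or the phase above it. It follows that the slow spectrum of the generator converges after rescaling (Theorem \ref{th:spec}).

Third, we prove that the stationary emission line is asymptotically Lorentzian, and we compute its width (Theorem \ref{th:line}).

Above threshold, the diffusion limit for solutions that start on the cycle holds in the whole range of stability found in \cite{FM}. The results on arbitrary initial states, the stationary state and the spectrum need control of the global dynamics of \eqref{eq:MB}. We prove them when $(\kappa-\gamma)\Cb^2<2(\kappa+\gamma)$. We make no claim beyond the second threshold.

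The main difficulty is to pass from macroscopic observables to all observables. We show that, after a time of order $\log n$, every bounded observable is Lipschitz at the scale of quantum fluctuations, uniformly in $n$. Near the attractor of \eqref{eq:MB} its gradient is even small on that scale. A de Finetti theorem then identifies it with a classical function.

The Lipschitz seminorm for the atoms is that of De Palma, Marvian, Trevisan and Lloyd \cite{DMTL}. The gradient bounds combine Lindblad's dissipation function \cite{Lin} with the idea behind the Bismut--Elworthy--Li formula \cite{EL}. Symmetric purification is the usual route to de Finetti theorems for mixed states \cite{CKMR}. Our Lyapunov function is of a type long used for the Lorenz equations (see \cite{Kuz} and the references there). Classical counterparts of our results are found in \cite{LLP,BGP}.

Section \ref{sec:main} states the main results. Section \ref{sec:classical} presents the tools that compare \eqref{eq:laser} with a classical evolution. All proofs are in Section \ref{sec:proofs}.

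\subsection{Notation}\label{sec:not}

The rotations $e^{\ii\theta Q}$ commute with the dynamics, so we pass to the rotating frame and take $\omega=0$. We write \eqref{eq:laser} as $\rho_t'=\cL_\star\rho_t$, with solution $\rho_t=\cT_{\star t}\rho$. The dual objects are $\cL$ and $O_t=\cT_tO$. A state is a density operator, and $\|X\|_\rho=(\tr\rho X^*X)^{1/2}$. Let $V=1+N/n$, and let $\mathfrak X_n$ be the Banach space of operators with $\|\eta\|_V=\|V^{1/2}\eta V^{1/2}\|_1<\infty$. A sequence of states $\rho^n$ has \emph{bounded energy} if $\sup_n\tr\rho^nV<\infty$.

The unbounded operators cause no difficulty. Without the term $\kappa_+\sum_j\sigma_j^+\rho\sigma_j^-$, the generator preserves each finite-dimensional space of operators supported in $\{Q\le q\}$. That term is bounded and raises $q$ by one. The Dyson series therefore defines $\cT_{\star t}$, and shows that it preserves the operators with rapidly decreasing matrix elements, on which \eqref{eq:laser} holds. Also, $\cT_t$ preserves the observables that change $Q$ by a bounded amount. We compute with such states and observables. The estimates extend to the general case by density and by Fej\'er means over the rotations.

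Points of $\mathbb R^5$ are written $x=(A,s)$, with $A=A_1+\ii A_2$ and $s\in\mathbb R^3$, and we put $S=(s_1-\ii s_2)/2$ and $D=s_3$. The vector field of \eqref{eq:MB} is $F$, and a dot over a function means $F\cdot\nabla$. The point $x_0$ is $A=S=0$, $D=d$. We use the functions
\[
y=gS-\kappa A,\qquad Z=\gamma A+gS ,
\]
and write $A\cdot S=\Re(\bar AS)$. The macroscopic observables $\hat x=(\hat A_1,\hat A_2,\hat s)$ are given by $\hat A=\hat A_1+\ii\hat A_2=a/\sqrt n$ and $\hat s=n^{-1}\sum_j\sigma_j$, where $\sigma_j$ is the vector of Pauli matrices of atom $j$. For $|s|\le1$, let
\[
\Sigma_x=|\sqrt nA\rangle\langle\sqrt nA|\otimes\big(\tfrac12(1+s\cdot\sigma)\big)^{\otimes n},
\]
where $|\alpha\rangle$ is the coherent vector. For $|s|>1$ we first replace $s$ by $s/|s|$.

We measure $\hat x$ as follows. Let $dv$ be the uniform probability on the sphere $|v|=3$, and $E(dv)=(1+v\cdot\sigma/3)\,dv$. Then $E\geq0$, $\int v_bE(dv)=\sigma^b$ and $\int v_bv_eE(dv)=3\delta_{be}$. Define
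\[
\Op(f)=\int f\Big(\frac{\alpha}{\sqrt n},\frac1n\sum_jv_j\Big)\,|\alpha\rangle\langle\alpha|\frac{d^2\alpha}\pi\otimes\bigotimes_jE(dv_j),\qquad \mu_\rho(f)=\tr\rho\Op(f).
\]
For a state $\rho$, $\mu_\rho$ is a probability measure on $\Omega=\mathbb C\times\{|s|\le3\}$. We abbreviate $\mu_{\rho_t}$ to $\mu_t$. We have $\Op(x_i)=\hat x_i$ and
\begin{equation}\label{eq:second}
\Op(|x-x_*|^2)=\sum_i(\hat x_i-x_{*i})^2+\frac{13}{2n},\qquad \mu_{\Sigma_{x_*}}(|x-x_*|^2)\le\frac{10}n\quad(|s_*|\le1).
\end{equation}

Throughout, $n$ is large, and $K,c>0$ denote constants independent of $n$ that may change from line to line.

\section{Quantum laser transition}\label{sec:main}

\subsection{Stationary states}

We consider the following regimes.
\begin{itemize}
\item[(B)] Below threshold: $\Cb<1$.
\item[(T)] At threshold: $\kappa,\gamma,g$ are fixed with $\kappa\gamma<g^2$, and $d$ depends on $n$ so that $\Cb=1+\lambda/\sqrt n$, with $\lambda\in\mathbb R$ fixed.
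\item[(L)] Locally stable lasing: $\Cb>1$ and $\gamma(\kappa-3\gamma)\Cb<\kappa^2+5\kappa\gamma$.
\item[(G)] Globally stable lasing: $\Cb>1$ and $(\kappa-\gamma)\Cb^2<2(\kappa+\gamma)$.
\end{itemize}
Condition (L) is the hypothesis of \cite{FM}. Condition (G) implies (L). It holds for all $\Cb>1$ when $\kappa\le\gamma$, and for $1<\Cb\le\sqrt2$ in any cavity. Put
\[
r^2=\frac{\gamma^2(\Cb-1)}{2g^2},\qquad \mathsf b=\frac{\gamma(\kappa\gamma+g^2)}{4(\kappa+\gamma)^2},\qquad \mathcal D=\frac{\mathsf b}{r^2}.
\]
When $\Cb>1$, the equilibria of \eqref{eq:MB} are $x_0$ and the circle
\[
\Gamma=\{|A|=r,\ S=\kappa A/g,\ D=d/\Cb\},
\]
which is the limit cycle of \cite{FM} seen in the rotating frame.

\begin{theorem}\label{th:stat}
Assume (B), (T) or (G). For large $n$, equation \eqref{eq:laser} has a unique stationary state $\varrho^n$. Let $\mathsf N_n$ be the photon number in this state.
\begin{itemize}
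\item Under (B), $\mathsf N_n$ converges in law to the geometric distribution on $\mathbb Z_+$ with mean
\[
\bar m=\frac{g^2(1+d)}{2\kappa(\kappa+\gamma)(1-\Cb)}.
\]
\item Under (T), $\mathsf N_n/\sqrt n$ converges in law, together with its mean, to the distribution on $I>0$ with density proportional to
\[
\exp\Big(-\frac{2\kappa(\kappa+\gamma)}{\gamma^2(\kappa\gamma+g^2)}\big(g^2I^2-\gamma^2\lambda I\big)\Big).
\]
\item Under (G), $\mathbb E|\mathsf N_n/n-r^2|\to0$. For each $k$, the reduced state of $k$ atoms converges to the uniform average over $\Gamma$ of $\big(\frac12(1+s\cdot\sigma)\big)^{\otimes k}$.
\end{itemize}
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:stat}. \end{proof}

\subsection{Long-time behavior}

To (T) and (L) we attach a time scale $T_n$, a slow variable $\xi(x)$, a parametrization $x(\xi)$ of the slow manifold, and a diffusion generator $\mathcal A$.

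Under (T), $T_n=\sqrt n$ and $\xi(x)=n^{1/4}Z/(\kappa+\gamma)\in\mathbb C$. The point $x(\xi)$ is $A=n^{-1/4}\xi$, $S=\kappa A/g$, $D=d$, and
\[
\mathcal A=\mathsf b\,\Delta+\frac{\kappa}{\gamma(\kappa+\gamma)}\big(\gamma^2\lambda-2g^2|\xi|^2\big)\,\xi\cdot\nabla .
\]
Under (L), $T_n=n$ and $\xi(x)=\arg A\in\mathbb R/2\pi\mathbb Z$. The point $x(\xi)$ is the point of $\Gamma$ with $\arg A=\xi$, and $\mathcal A=\mathcal D\,\partial_\xi^2$.

In both cases $P_\tau=e^{\tau\mathcal A}$ is reversible with respect to a probability $\pi$. For $\tau>0$ it has a bounded continuous kernel with respect to $\pi$. Under (T) this is the ultracontractivity of gradient diffusions with a quartic potential \cite{DS,KKR}. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\mathcal A$ in $L^2(\pi)$. Under (L) they are the numbers $m^2\mathcal D$, $m\in\mathbb Z$.

\begin{definition}
A sequence of states $\rho^n$ with bounded energy is \emph{prepared with limit} $\nu$ if the law of $\xi$ under $\mu_{\rho^n}$ converges weakly to $\nu$ and, in addition,
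\[
\mu_{\rho^n}(|x-x_0|^2)=O(n^{-1/2})\ \text{ under (T)},\qquad \mu_{\rho^n}(\dist(x,\Gamma))\to0\ \text{ under (L)}.
\]
\end{definition}

For example, $\Sigma_{x(\xi)}$ is prepared with limit $\delta_\xi$. Prepared states may be entangled, and need not be permutation invariant.

\begin{theorem}\label{th:diff}
Assume (T) or (L), and fix $\tau>0$. Let $\rho^n$ and $\tilde\rho^n$ be prepared with limits $\nu$ and $\tilde\nu$.
\begin{itemize}
\item[(a)] The sequence $\rho^n_{\tau T_n}$ is prepared with limit $\nu P_\tau$.
\item[(b)] With the total variation norm on the right-hand side,
\[
\lim_{n\to\infty}\big\|\rho^n_{\tau T_n}-\tilde\rho^n_{\tau T_n}\big\|_1=\|\nu P_\tau-\tilde\nu P_\tau\| .
\]
\item[(c)] Under (T) or (G), if $\eta^n$ is any sequence of states with bounded energy, then every subsequence of $\eta^n_{\tau T_n}$ has a prepared subsequence.
\end{itemize}
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:diff}. \end{proof}

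We next describe the spectrum of $\cL_\star$ on $\mathfrak X_n$, with no restriction to a symmetry sector.

\begin{theorem}\label{th:spec}
Assume (T) or (G), and let $\lambda_k<M<\lambda_{k+1}$. For large $n$, the spectrum of $T_n\cL_\star$ in $\{\Re z\ge-M\}$ consists of $k+1$ eigenvalues, counted with algebraic multiplicity. They converge to $-\lambda_0,\dots,-\lambda_k$. For each $c<\lambda_1$ there is a $K$ such that, for all large $n$, all states $\rho$ and all $t\ge0$,
\begin{equation}\label{eq:mix}
\|\rho_t-\varrho^n\|_V\le Ke^{-ct/T_n}\tr\rho V .
\end{equation}
Under (B) there are $K,c>0$ such that $\|\rho_t-\varrho^n\|_V\le Kn\,e^{-ct}\tr\rho V$.
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:spec}. \end{proof}

\begin{remark}
The spectral gap is thus at least $c$ under (B), $(\lambda_1+o(1))/\sqrt n$ under (T), and $(\mathcal D+o(1))/n$ under (G). Restoring $\omega$ adds $-\ii m\omega$ to the generator on the sector $[Q,\eta]=m\eta$. The maps used in the proof commute with rotations. Hence under (G) the slow eigenvalues become $-\ii m\omega-m^2\mathcal D/n+o(1/n)$, $m\in\mathbb Z$.
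\end{remark}

Finally, consider the normalized correlation function of the stationary field,
\[
G_n(t)=\frac{\tr\big(a^\dagger\,\cT_{\star t}(a\varrho^n)\big)}{\tr\varrho^nN}.
\]

\begin{theorem}\label{th:line}
Assume (G). Then $G_n(n\tau)\to e^{-\mathcal D\tau}$ for all $\tau>0$, and, uniformly in $\varpi\in\mathbb R$,
\[
\frac1n\,\Re\int_0^\infty e^{-\ii\varpi t/n}G_n(t)\,dt\longrightarrow\frac{\mathcal D}{\mathcal D^2+\varpi^2}.
\]
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:line}. \end{proof}

\begin{remark}
Let $\bar N=nr^2$ be the mean photon number to leading order, and $D_*=d/\Cb$ the inversion on the cycle. The full width of the limiting line at half maximum is
\[
\frac{2\mathcal D}n=\frac{\kappa}{\bar N}\cdot\Big(\frac{\gamma}{\kappa+\gamma}\Big)^2\cdot\frac{1+D_*}{2D_*}.
\]
The three factors are the Schawlow--Townes width above threshold, the bad-cavity factor, and the correction for incomplete inversion \cite{Haken,Lax}.
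\end{remark}

\section{Classical approximation of the master equation}\label{sec:classical}

We begin with the evolution of $\mu_t$. Let $\mathcal G=F\cdot\nabla+n^{-1}\mathcal B$, where
\begin{align*}
\mathcal B={}&2\kappa\,\partial_A\partial_{\bar A}+3\gamma\,\partial_S\partial_{\bar S}-g\big(1+\tfrac D2\big)(\partial_A\partial_{\bar S}+\partial_{\bar A}\partial_S)\\
&+\big(gS\partial_A+g\bar S\partial_{\bar A}-2\gamma d\,s\cdot\nabla_s+6\gamma\partial_D\big)\partial_D .
\end{align*}

\begin{theorem}\label{th:dynkin}
If $f$ is $C^3$ and its derivatives have polynomial growth, then
\[
\Big|\frac d{dt}\mu_t(f)-\mu_t(\mathcal Gf)\Big|\le Kn^{-2}\,\mu_t(1+|A|)\,\sup_\Omega|\nabla\nabla_s^2f| .
\]
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:dynkin}. \end{proof}

The coefficients of $\mathcal B$ are bounded on $\Omega$, but $\mathcal B$ need not be elliptic. Lyapunov arguments still apply, because $\mu_t$ is positive. For $\zeta\in\mathbb R$ and $\phi$ defined on $\mathbb C$,
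\begin{equation}\label{eq:bzeta}
\mathcal B\big[\phi(\zeta A+gS)\big]=\tfrac14b_\zeta(D)\,\Delta\phi,\qquad b_\zeta(D)=2\kappa\zeta^2+3\gamma g^2-\zeta g^2(2+D).
\end{equation}
In particular $b_\gamma(\kappa\gamma/g^2)=4(\kappa+\gamma)^2\mathsf b$.

We turn to general observables. Let $\mathbb E_j$ be the normalized partial trace over atom $j$, viewed as a projection onto the algebra $\mathfrak A_j$ of operators that act trivially on that atom. With $\partial_j^bO=\mathbb E_j(\sigma_j^bO)$ we have $O=\mathbb E_jO+\sum_b\sigma_j^b\,\partial_j^bO$. Let $\|O\|_j=\dist(O,\mathfrak A_j)$, which is comparable to $\max_b\|\partial_j^bO\|$. Define
\[
\ell(O)=\|[a,O]\|+\|[a^\dagger,O]\|+\sqrt n\,\max_j\|O\|_j .
\]
We write $a^\sharp$ for $a$ or $a^\dagger$, and $O^{\rm sym}$ for the average of $O$ over the permutations of the atoms. The next result holds for all values of the parameters.

\begin{theorem}\label{th:smooth}
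There is a time $t_n=O(\log n)$ such that, for $\|O\|\le1$ and $t\ge t_n$,
\[
\ell(O_t)\le K,\qquad \|[a^\sharp,\partial_j^bO_t]\|\le Kn^{-1/2},\qquad \|\cT_t(O-O^{\rm sym})\|\le n^{-1}.
\]
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:smooth}. \end{proof}

Set $f_O(x)=\tr\Sigma_xO$. Our de Finetti theorem compares $O$ with $\Op(f_O)$ on the whole system, and not only on marginals.

\begin{theorem}\label{th:definetti}
If $O$ is bounded, self-adjoint and permutation invariant, then
\[
\|O-\Op(f_O)\|\le K\ell(O),
\]
with an absolute constant $K$.
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:definetti}. \end{proof}

Theorems \ref{th:smooth} and \ref{th:definetti} give only an error of order one. Near the attractor the error is small. Let $\mathcal Z=\{x_0\}$ under (B) and (T), and $\mathcal Z=\Gamma$ under (L). Let $\varepsilon(T)=e^{-cT}$ under (B), with $c$ small, and $\varepsilon(T)=T^{-1/2}$ otherwise.

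\begin{theorem}\label{th:reduce}
Assume (B), (T) or (L). Let $O$ be self-adjoint with $\|O\|\le1$, let $t\ge t_n+2\log n$, and put $f=f_{O_t}$. For $1\le T\le\log n$, every state $\rho$ and almost every $x$,
\begin{align}
|\tr\rho\,O_t-\mu_\rho(f)|&\le K\varepsilon(T)+Ke^{KT}\big(\mu_\rho(\dist(\cdot,\mathcal Z))+n^{-1/4}\big)^{1/2},\label{eq:red1}\\
n^{-1/2}|\nabla f(x)|&\le K\min\big\{1,\ \varepsilon(T)+e^{KT}\big(\dist(x,\mathcal Z)+n^{-1/2}\big)\big\}.\label{eq:red2}
\end{align}
\end{theorem}

\begin{proof} Deferred to Section \ref{pf:reduce}. \end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of the theorems of Section \ref{sec:classical}}

We use repeatedly that the Hamiltonian equals $g\sum_j(\hat A_1\sigma_j^2+\hat A_2\sigma_j^1)$, and that $[\hat A_1,\hat A_2]=\ii/(2n)$. The index $\alpha$ refers to the two field coordinates, and $b,e$ to the three atomic ones.

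\subsubsection{Proof of Theorem \ref{th:dynkin}}\label{pf:dynkin}

Let $\langle\cdot\rangle$ denote integration against $\bigotimes_jE(dv_j)$ at fixed $A$. Then $\Op(f)$ is the anti-Wick quantization of the matrix-valued function $\Phi(A)=\langle f(x)\rangle$. Under anti-Wick quantization,
\begin{equation}\label{eq:antiwick}
\hat A\Op(f)=\Op(Af),\qquad \Op(f)\hat A=\Op(Af-n^{-1}\partial_{\bar A}f),
\end{equation}
and the same rules and their adjoints hold for matrix-valued functions. Hence $\cL\Op(f)$ is the quantization of
\[
-\kappa(A\partial_A+\bar A\partial_{\bar A})\Phi+\frac{2\kappa}n\partial_A\partial_{\bar A}\Phi+\sum_j\cL_{j,A}\Phi+\frac gn\sum_j\big(\sigma_j^-\,\partial_A\Phi+\partial_{\bar A}\Phi\,\sigma_j^+\big).
\]
Here $\cL_{j,A}$ is the generator of atom $j$ in the classical field $A$. It satisfies $\cL_{j,A}1=0$ and $\cL_{j,A}\sigma^b_j=F_b(A,\sigma_j)$. Write $F_b(A,s)=(Bs+c_0)_b$, where $c_0=(0,0,2\gamma d)$ and the symmetric part of $B=B(A)$ is $-\mathrm{diag}(\gamma,\gamma,2\gamma)$.

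The point $x^j=x-(0,v_j/n)$ does not depend on $v_j$. By Taylor's formula,
\[
\Phi=\Big\langle f(x^j)+\frac3{2n^2}\Delta_sf(x^j)\Big\rangle+\frac1n\,\sigma_j\cdot\langle\nabla_sf(x^j)\rangle+O(n^{-3}),
\]
and likewise for $\partial_A\Phi$ with one term fewer. Also, for any function $h$,
\begin{multline}\label{eq:rule}
(m_0+m\cdot\sigma_j)\langle h(x^j)\rangle=\big\langle(m_0+m\cdot v_j)h(x)\big\rangle\\-\frac1n\big\langle(3m+m_0v_j)\cdot\nabla_sh(x)\big\rangle+O\big(n^{-2}\sup|\nabla_s^2h|\big),
\end{multline}
as one sees by expanding the right-hand side about $x^j$. Therefore
\[
\sum_j\cL_{j,A}\Phi\simeq\Big\langle\sum_bF_b\partial_bf-\frac1n\sum_{b,e}(3B_{be}+c_{0b}s_e)\partial_b\partial_ef\Big\rangle .
\]
Next, $\sigma\cdot\nabla_s=\sigma^-\partial_S+\sigma^+\partial_{\bar S}+\sigma^3\partial_D$, while $\sigma^-\sigma^-=0$, $\sigma^-\sigma^+=(1-\sigma^3)/2$ and $\sigma^-\sigma^3=\sigma^-$. So \eqref{eq:rule} gives
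\[
\frac gn\sum_j\sigma_j^-\partial_A\Phi\simeq\Big\langle gS\partial_Af+\frac gn\Big(-\frac32\partial_{\bar S}+\frac{1-D}2\partial_{\bar S}+S\partial_D\Big)\partial_Af\Big\rangle .
\]
In both formulas the error has norm at most $Kn^{-2}(1+|A|)\sup_\Omega|\nabla\nabla_s^2f|$. Adding the terms, with $\partial_{s_1}^2+\partial_{s_2}^2=\partial_S\partial_{\bar S}$, we obtain $\langle\mathcal Gf\rangle$. \qed

\subsubsection{Proof of Theorem \ref{th:smooth}}\label{pf:smooth}

\emph{The field.} For self-adjoint $O$, the operator $\mathcal C(O)=\cL(O^2)-O\cL O-(\cL O)O$ satisfies
\[
\tr\rho\,\mathcal C(O)=2\kappa\|[a,O]\|_\rho^2+\sum_{j,\pm}\kappa_\pm\|[\sigma_j^\pm,O]\|_\rho^2 .
\]
Differentiating $\tr\rho_uO_{t-u}^2$ in $u$ gives, for every state $\rho$,
\begin{equation}\label{eq:cdc}
\int_0^t\tr\rho_u\,\mathcal C(O_{t-u})\,du\le\|O\|^2 .
\end{equation}
A direct computation shows that
\begin{equation}\label{eq:acomm}
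[a,\cL O]=\cL[a,O]-\kappa[a,O]-\frac g{\sqrt n}\sum_j[\sigma_j^-,O].
\end{equation}
Hence $h(u)=\tr\rho_u[a,O_{t-u}]$ satisfies $|h|+|h'|\le K(\tr\rho_u\mathcal C(O_{t-u}))^{1/2}$. For $t\le1$ we get
\[
|h(0)|\le\frac1t\int_0^t|h|+\int_0^t|h'|\le Kt^{-1/2}\|O\|.
\]
Since $\rho$ is arbitrary and $\cT_t$ is a contraction semigroup, every bounded $O$ satisfies
\begin{equation}\label{eq:field}
\|[a^\sharp,\cT_tO]\|\le K(1+t^{-1/2})\|O\|,\qquad t>0 .
\end{equation}
The same bound holds for the semigroup $\cT^{j}$ in which atom $j$ is removed.

\emph{The atoms.} Let $\mathcal V_jO=\ii g[\hat A_1\sigma_j^2+\hat A_2\sigma_j^1,O]$. For $Y\in\mathfrak A_j$,
\begin{equation}\label{eq:Vj}
\|\mathcal V_jY\|\le Kn^{-1/2}\big(\|[a,Y]\|+\|[a^\dagger,Y]\|\big),
\end{equation}
and $\cT_tY=\cT_t^jY+\int_0^t\cT_{t-u}\mathcal V_j\cT_u^jY\,du$. Since $\cT^j_tY\in\mathfrak A_j$, \eqref{eq:field} yields
\begin{equation}\label{eq:stay}
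\|\cT_tY\|_j\le Kn^{-1/2}\|Y\|,\qquad Y\in\mathfrak A_j,\quad t\le1 .
\end{equation}
Let $\varsigma=\min\{\kappa_+,\kappa_-\}/2$. Lowering both rates of atom $j$ by $2\varsigma$ gives another GKSL generator $\cL'$, and
\[
\cL O-\cL'O=\varsigma\big(\sigma_j^1O\sigma_j^1+\sigma_j^2O\sigma_j^2-2O\big)=\varsigma\big(4\mathbb E_jO-\sigma_j^3O\sigma_j^3-3O\big).
\]
The semigroup $\mathcal U_t$ generated by $\cL-4\varsigma\mathbb E_j$ therefore has norm at most $e^{-2\varsigma t}$. Moreover
\[
\cT_1=\mathcal U_1+4\varsigma\int_0^1\cT_{1-u}\,\mathbb E_j\,\mathcal U_u\,du .
\]
By \eqref{eq:stay}, $\|\cT_1O\|_j\le(e^{-2\varsigma}+Kn^{-1/2})\|O\|$. Apply this to $O-Y$, with $Y\in\mathfrak A_j$ a near-best approximation of $O$, and apply \eqref{eq:stay} to $Y$. We obtain $\|\cT_1O\|_j\le e^{-2\varsigma}\|O\|_j+Kn^{-1/2}\|O\|$. By iteration,
\begin{equation}\label{eq:atoms}
\|\cT_tO\|_j\le K\big(e^{-2\varsigma t}+n^{-1/2}\big)\|O\| .
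\end{equation}
Together with \eqref{eq:field}, this proves the first assertion.

\emph{The mixed estimate.} For a field operator $X$, and with $X\circ Y=\frac12(XY+YX)$,
\begin{equation}\label{eq:pauli}
[X\sigma_j^e,O]=\sigma_j^e[X,\mathbb E_jO]+\sum_b(X\circ\partial_j^bO)\,[\sigma_j^e,\sigma_j^b]+[X,\partial_j^eO].
\end{equation}
The operator $Y_t=O_t-\mathbb E_jO_t$ solves $Y'=\cL Y+R$, where
\[
R_t=\mathcal V_j\mathbb E_jO_t-\mathbb E_j\mathcal V_jO_t-2\gamma d\,\partial_j^3O_t .
\]
By \eqref{eq:pauli} and the first assertion, $\|Y_t\|+\|R_t\|\le Kn^{-1/2}$ for $t\geq K\log n$. Apply \eqref{eq:field} to $Y_t=\cT_1Y_{t-1}+\int_0^1\cT_uR_{t-u}\,du$. This gives $\|[a^\sharp,Y_t]\|\le Kn^{-1/2}$, which is the second assertion.

\emph{Symmetrization.} If $O$ is odd under the exchange of atoms $j$ and $k$, then so is $O_t$, and $\mathbb E_j\mathbb E_kO_t=0$. Hence $\|O_t\|\le2\|O_t\|_j+2\|O_t\|_k$. By \eqref{eq:atoms}, the norm is halved in a time independent of $n$, so $\|O_t\|\le Ke^{-ct}\|O\|$. Every permutation is a product of at most $n$ transpositions. Thus $\|\cT_t(O-O^{\rm sym})\|\le Kne^{-ct}\|O\|$ for all $O$. \qed

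\subsubsection{Proof of Theorem \ref{th:definetti}}\label{pf:definetti}

Define the gradient of an operator by
\[
\nabla_{A_1}O=2\ii n[\hat A_2,O],\qquad\nabla_{A_2}O=-2\ii n[\hat A_1,O],\qquad\nabla_{s_b}O=\sum_j\partial_j^bO .
\]
For $|s|<1$ we have $\nabla f_O(x)=\tr\Sigma_x\nabla O$. On the other hand, changing one $v_j$ moves $x$ by at most $6/n$. With \eqref{eq:antiwick}, these two facts give
\begin{equation}\label{eq:lips}
\Lip f_O\le K\sqrt n\,\ell(O),\qquad\ell(\Op(f))\le Kn^{-1/2}\Lip f .
\end{equation}

\begin{lemma}\label{le:measure}
Let $X_1,\dots,X_m$ be self-adjoint operators with $\|[X_i,X_k]\|\le K$, and let $\rho$ be a state. There are states $\rho_q$, $q\in\mathbb R^m$, and a probability $\mathsf p$ such that $\rho'=\int\rho_q\,\mathsf p(dq)$ satisfies, for all bounded $O$,
\[
\int\sum_i\|X_i-q_i\|^2_{\rho_q}\,\mathsf p(dq)\le K',\qquad|\tr(\rho-\rho')O|\le K'\sum_i\|[X_i,O]\| .
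\]
Here $K'$ depends only on $K$ and $m$.
\end{lemma}

\begin{proof}
Measure $X_1,\dots,X_m$ in turn, with Kraus operators $\pi^{-1/4}e^{-(X_i-q_i)^2/2}$, and let $\rho_q$ be the conditional state. Averaged over its outcome, the $i$th measurement is conjugation by $e^{\ii\vartheta X_i}$, where $\vartheta$ is a centered Gaussian variable of variance $1/2$. This gives the second bound. Just after the $i$th measurement, the mean of $(X_i-q_i)^2$ is $1/2$. Each later conjugation changes $X_i$ by an operator of norm at most $K|\vartheta|$. This gives the first bound.
\end{proof}

We claim that, for $O$ as in the theorem,
\begin{equation}\label{eq:product}
\|O\|\le\sup_{|s|\le1}|\tr\Sigma_xO|+K\ell(O).
\end{equation}
Apply this to $O-\Op(f_O)$. By \eqref{eq:lips} its seminorm is at most $K\ell(O)$. By \eqref{eq:second}, so is $|\tr\Sigma_x(O-\Op(f_O))|$. The theorem follows, and it remains to prove the claim.

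It suffices to estimate $\tr\rho O$ for permutation invariant states $\rho$. Regard $\rho^{1/2}$ as a vector in the doubled space, and trace out the second copy of the field. This extends $\rho$ to a state on $\ell^2(\mathbb Z_+)\otimes\mathrm{Sym}^n(\mathbb C^4)$. We extend $O$ by the identity.

Let $h_1,\dots,h_{16}$ be a Hilbert--Schmidt orthonormal basis of the Hermitian $4\times4$ matrices, and put $X_i=n^{-1/2}\sum_j(h_i)_j$. Apply Lemma \ref{le:measure} to these operators and to $\sqrt n\hat A_1$, $\sqrt n\hat A_2$. This changes $\tr\rho O$ by at most $K\ell(O)$. It produces states $\rho_q$ on the same symmetric space. If $\mathsf v_q$ is the sum of the $18$ variances in $\rho_q$, then $\int\mathsf v_q\,\mathsf p(dq)\le K$.

Fix $q$, and let $\varrho_1$ be the one-atom marginal of $\rho_q$. Since $\sum_ih_i\otimes h_i$ is the swap operator, $\sum_iX_i^2=n+3$ on the symmetric space. Hence
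\[
\mathsf v_q\ge n+3-n\tr\varrho_1^2\ge n(1-\|\varrho_1\|).
\]
So there is a unit vector $\psi\in\mathbb C^4$ such that each atom is in the state $\psi$ with probability at least $1-\mathsf v_q/n$. Replace the atoms by $\psi$ one at a time. Step $j$ changes the state by an operator of trace norm at most $4(\mathsf v_q/n)^{1/2}$, and the partial trace of that operator over atom $j$ is zero. The expectation of $O$ therefore changes by at most $4(\mathsf v_q/n)^{1/2}\|O\|_j$ in this step, and by at most $4\mathsf v_q^{1/2}\ell(O)$ in total.

Finally, let $\tilde a=a-\tr\rho_qa$, so that $\|\tilde a\|^2_{\rho_q}\le\mathsf v_q$. Evolve the field with the generator $\mathsf D[\tilde a]$. The state converges to a coherent state. The expectation of $O$ has derivative equal to that of $\frac12(\tilde a^*[O,a]+[a^\dagger,O]\tilde a)$, which is at most $\ell(O)\mathsf v_q^{1/2}e^{-t/2}$ in modulus. We have reached a state whose restriction is some $\Sigma_x$, at a total cost $K\mathsf v_q^{1/2}\ell(O)$. Averaging over $q$ proves \eqref{eq:product}. \qed

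\subsubsection{Proof of Theorem \ref{th:reduce}}\label{pf:reduce}

We first record the linear stability of $\mathcal Z$. Under (B), let
\begin{equation}\label{eq:W}
W=q_0|A|^2+|S|^2+\tfrac14(D-d)^2,
\end{equation}
where $q_0=|d|$ if $d\ne0$, and $q_0>0$ is small if $d=0$. Then
\begin{equation}\label{eq:Wdot}
\dot W=-2\kappa q_0|A|^2+2g(q_0+d)A\cdot S-2\gamma|S|^2-\gamma(D-d)^2\le-cW ,
\end{equation}
so $DF(x_0)$ is stable. Under (T), the eigenvalues of $DF(x_0)$ are $O(n^{-1/2})$, $-\kappa-\gamma+O(n^{-1/2})$ and $-2\gamma$, and the matrix is uniformly diagonalizable. Under (L), the eigenvalues on $\Gamma$ are $0$, $-\kappa-\gamma$, and the roots of
\[
z^3+(\kappa+3\gamma)z^2+2\gamma(\kappa+\gamma\Cb)z+4\kappa\gamma^2(\Cb-1).
\]
By the Routh--Hurwitz criterion these roots have negative real parts; this is the computation of \cite{FM}. In all cases $J=DF(x_*)$, $x_*\in\mathcal Z$, satisfies $\|e^{uJ}\|\le K$ for $0\le u\le\log n$.

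Let $G_t=n^{-1/2}\nabla O_t$, a vector of five self-adjoint operators, and let $G_{j,t}^b=\sqrt n\,\partial_j^bO_t$. For $t\ge t_n$ all these operators have norm at most $K$, and $G^b=n^{-1}\sum_jG^b_j$.

\begin{lemma}\label{le:grad}
Let $x_*\in\mathcal Z$, $1\le T\le\log n$ and $t\ge t_n+2T$. For a state $\rho$, put $\delta^2=\mu_\rho(|x-x_*|^2)$. Then
\[
|\tr\rho\,G_t|+\max_{j,b}|\tr\rho\,G_{j,t}^b|\le K\varepsilon(T)+Ke^{KT}\delta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:second}, $\delta\ge n^{-1/2}$. Since $|F(x)|\le K|x-x_*|$ on $\Omega$, Theorem \ref{th:dynkin} and Gronwall's lemma give
\begin{equation}\label{eq:loc}
\|\hat x_i-x_{*i}\|_{\rho_u}\le\mu_u(|x-x_*|^2)^{1/2}\le Ke^{Ku}\delta .
\end{equation}
From \eqref{eq:acomm} and \eqref{eq:pauli} we obtain, for times $t\ge t_n$,
\begin{align}
\partial_tG^\alpha&=\cL G^\alpha-\kappa G^\alpha+\frac1n\sum_{j,b}(\partial_\alpha F_b)(\sigma_j)\,G_j^b,\label{eq:E1}\\
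\partial_tG_j^e&=\cL G_j^e+\sum_b(\partial_eF_b)(\hat A)\circ G_j^b+\sum_\alpha(\partial_eF_\alpha)\,G^\alpha+O(n^{-1/2}).\label{eq:E2}
\end{align}
Here $\partial_\alpha F_b$ is linear in $s$, $\partial_eF_b$ is affine in $A$, and $\partial_eF_\alpha$ is constant. The error in \eqref{eq:E2} is in operator norm. It consists of $\mathcal V_jG_j^e$ and the terms $\sqrt n[\hat A_\alpha,O_t-\mathbb E_jO_t]$, which are bounded by \eqref{eq:Vj} and the mixed estimate of Theorem \ref{th:smooth}.

Let $\Delta_j^b=G_j^b-G^b$. The terms $G^\alpha$ cancel in the equation for $\Delta_j$. By \eqref{eq:loc}, the vector $k(u)=\tr\rho_u\Delta_{j,t'-u}$ satisfies
\[
-k'=B(A_*)^\top k+O(e^{Ku}\delta),
\]
with $B$ as in Section \ref{pf:dynkin}. Since $\|e^{uB}\|\le e^{-\gamma u}$, we get
\begin{equation}\label{eq:Delta}
|\tr\rho\,\Delta^b_{j,t'}|\le Ke^{-\gamma T}+Ke^{KT}\delta,\qquad t'\ge t_n+T .
\end{equation}
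The same bound holds for $\tr\rho\,\sigma_j^e\Delta_{j,t'}^b$. Indeed,
\[
\rho\,\sigma_j^e=\frac14\sum_{m=0}^3\ii^m(1+\ii^m\sigma_j^e)\rho(1+\ii^m\sigma_j^e)^*,
\]
and each of these positive operators has trace at most $4$ and second moment about $x_*$ at most $K\delta^2$.

In \eqref{eq:E1}, write $G_j^b=G^b+\Delta_j^b$, and average \eqref{eq:E2} over $j$. Using \eqref{eq:loc}, and \eqref{eq:Delta} for the states $\rho_u$, we find that $h(u)=\tr\rho_uG_{t-u}$ satisfies
\[
-h'=J^\top h+O\big(e^{-\gamma T}+e^{KT}\delta\big),\qquad0\le u\le T .
\]
Consequently, for all such $u$,
\begin{equation}\label{eq:bismut}
|h(0)|\le\|e^{uJ}\|\,|h(u)|+KT\big(e^{-\gamma T}+e^{KT}\delta\big).
\end{equation}
Each $\partial_j^bO$ is a constant times the anticommutator of a Pauli matrix with $[\sigma_j^1,O]$ or $[\sigma_j^2,O]$. For instance, $\{\sigma_j^2,[\sigma_j^1,O]\}=-4\ii\,\partial_j^3O$. For self-adjoint $O$ it follows that $|\tr\rho\,\partial_j^bO|\le K\sum_\pm\|[\sigma_j^\pm,O]\|_\rho$. Hence $|h(u)|^2\le K\tr\rho_u\mathcal C(O_{t-u})$, and \eqref{eq:cdc} gives $\int_0^T|h|^2\le K$. Averaging \eqref{eq:bismut} over $u\in[T/2,T]$ bounds $h(0)$ as claimed. Then \eqref{eq:Delta} bounds $\tr\rho\,G_{j,t}^b$.
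\end{proof}

The lemma with $\rho=\Sigma_x$, together with \eqref{eq:lips}, gives \eqref{eq:red2}.

For \eqref{eq:red1} we may assume, by Theorem \ref{th:smooth}, that $O$ is permutation invariant. Put $\delta=\mu_\rho(\dist(\cdot,\mathcal Z))+n^{-1/4}$, which we may assume is at most $1$. For $x_*\in\mathcal Z$, let
\[
R=\sum_i(\hat x_i-x_{*i})^2,\qquad\chi=(1+R/\delta)^{-1}.
\]
Then $\chi R\chi\le\delta$ and $(1-\chi)^2\le R/\delta$. From $[X,\chi]=-\chi[X,R]\chi/\delta$ we get $\ell(\chi)\le K(n\delta)^{-1/2}\le K\sqrt\delta$. Apply Lemma \ref{le:grad} to the positive operators $\chi\rho'\chi$, where $\rho'$ is an arbitrary state. It shows that $\|\chi G^\alpha_t\chi\|$ and $\|\chi G_{j,t}^b\chi\|$ are at most $K\varepsilon'$, where $\varepsilon'=\varepsilon(T)+e^{KT}\sqrt\delta$. By the Leibniz rule, $\ell(\chi O_t\chi)\le K\varepsilon'$. Theorem \ref{th:definetti} now gives
\[
\|\chi O_t\chi-\Op(f_{\chi O_t\chi})\|\le K\varepsilon' .
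\]
For any state $\rho'$, removing the factors $\chi$ changes the expectation by at most $2(\tr\rho'R/\delta)^{1/2}$. Apply this to $\rho'$, and also to the states $\Sigma_x$ that define $f_{\chi O_t\chi}$. With \eqref{eq:second} we obtain
\begin{equation}\label{eq:localred}
|\tr\rho'(O_t-\Op(f))|\le K\varepsilon'+K\delta^{-1/2}\mu_{\rho'}(|x-x_*|^2)^{1/2}.
\end{equation}

Finally, apply Lemma \ref{le:measure} to $\rho$ with $X_i=n^{1/4}\hat x_i$. By \eqref{eq:lips}, this changes the expectations of $O_t-\Op(f)$ and of $\Op(\dist(\cdot,\mathcal Z))$ by at most $Kn^{-1/4}$. Let $x_*(q)$ be a point of $\mathcal Z$ nearest to $n^{-1/4}q$. The triangle inequality gives
\[
\int\mu_{\rho_q}(|x-x_*(q)|^2)^{1/2}\,\mathsf p(dq)\le K\delta .
\]
Averaging \eqref{eq:localred} over $\rho'=\rho_q$ proves \eqref{eq:red1}. \qed

\subsection{Proof of Theorem \ref{th:diff}}\label{pf:diff}

Theorem \ref{th:dynkin} is exact for functions of $A$ alone. As $|S|\le3/2$ on $\Omega$, it gives
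\begin{equation}\label{eq:energy}
\mu_t(|A|^{2k})\le e^{-\kappa t}\mu_0(|A|^{2k})+K,\qquad k=1,2 .
\end{equation}
So bounded energy persists for all times, and $\cT_{\star t}$ is uniformly bounded on $\mathfrak X_n$.

We shall use the coordinates $(A,y,p)$ and the potential $U$ given by
\[
p=g^2(D-d)+\frac{2\kappa g^2}\gamma|A|^2,\qquad U(A)=\frac{\kappa g^2}{2\gamma}(|A|^2-r^2)^2 ,
\]
where $r^2$ may be negative under (T). With $\beta=4g^2(\kappa/\gamma-1)$, equations \eqref{eq:MB} become
\begin{equation}\label{eq:Ayp}
\dot A=y,\qquad\dot y=-(\kappa+\gamma)y-\nabla U+pA,\qquad\dot p=-2\gamma p+\beta A\cdot y .
\end{equation}
Moreover,
\begin{equation}\label{eq:Z}
Z=(\kappa+\gamma)A+y,\qquad\dot Z=(g^2D-\kappa\gamma)A=pA-\nabla U .
\end{equation}

\begin{lemma}\label{le:T}
Assume (T) and bounded energy. Put $\mathsf e=|y|^2+(D-d)^2+|S|^4$ and $m(t)=\mu_t(|x-x_0|^2)$. Then
\[
m(t)\le K\big(n^{-1/2}+\min\{m(0),1/t\}\big),\qquad\int_0^t\mu_u(\mathsf e)\,du\le K\big(m(0)+t/n\big).
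\]
\end{lemma}

\begin{proof}
Take $q_0=d$ in \eqref{eq:W}. The identity in \eqref{eq:Wdot} reads
\[
\dot W=-\frac{2d}\kappa|y|^2-\gamma(D-d)^2+2\gamma(\Cb-1)|S|^2 .
\]
On $\Omega$, the derivative of $(D-d)|S|^2$ along $F$ equals
\[
-\frac{4g^2}\kappa|S|^4+O\big(|y||S|^2+|D-d||S|^2+|D-d||y|\big).
\]
For small $\epsilon>0$, the function $\mathcal W=W+\epsilon(D-d)|S|^2$ is comparable to $|x-x_0|^2$ on $\Omega$. It satisfies $\dot{\mathcal W}\le-c\,\mathsf e+Kn^{-1/2}|S|^2\le-c'\mathsf e+K/n$. By Theorem \ref{th:dynkin},
\begin{equation}\label{eq:LyapT}
\frac d{dt}\mu_t(\mathcal W)\le-c\,\mu_t(\mathsf e)+K/n .
\end{equation}
This gives the second bound. Since $\mathcal W\le K(\mathsf e+\mathsf e^{1/2})$ and $\mu_t(\mathcal W)$ is bounded, $\mu_t(\mathsf e)\ge c\,\mu_t(\mathcal W)^2$. The first bound follows by comparison with the Riccati equation.
\end{proof}

Under (L), $\Gamma$ is an exponentially stable equilibrium of \eqref{eq:MB} modulo rotations. A quadratic Lyapunov function for the quotient system gives a smooth rotation invariant function $w$ near $\Gamma$ with $w\asymp\dist(\cdot,\Gamma)^2$ and $\dot w\le-cw$. Fix a small $\delta_0>0$, and let $1_\Gamma$ be the indicator of $\{w\le\delta_0\}$. A \emph{cutoff} is a smooth non-increasing function $\chi$ of $w$ that equals $1$ near $\Gamma$ and is supported in $\{w\le\delta_0\}$. Note that $\dot\chi\ge0$.

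\begin{lemma}\label{le:L}
Assume (L), bounded energy, and $\mu_0(\dist(\cdot,\Gamma))\to0$. For each $\tau$ and each cutoff $\chi$,
\[
\int_0^{\tau n}\mu_t(w1_\Gamma)\,dt\le K,\qquad\int_0^{\tau n}\mu_t(\dot\chi)\,dt\to0,\qquad\sup_{t\le\tau n}\mu_t(\dist(\cdot,\Gamma))\to0 .
\]
\end{lemma}

\begin{proof}
Let $\tilde w$ be a smooth non-decreasing function of $w$, equal to $w$ on $\{w\le\delta_0\}$ and constant outside $\{w\le2\delta_0\}$. Then $\mathcal G\tilde w\le-cw1_\Gamma+K/n$, which gives the first bound. Since $|\mathcal B\chi|\le K_\chi w1_\Gamma$, it follows that
\[
\mu_t(\chi)=\mu_0(\chi)+\int_0^t\mu_u(\dot\chi)\,du+O(1/n),\qquad t\le\tau n .
\]
Now $\mu_0(\chi)\to1$, $\chi\le1$ and $\dot\chi\ge0$. This gives the second bound, and shows that $\mu_t(\chi)\to1$ uniformly. The support of $\chi$ can be taken arbitrarily small, and the energy is bounded, so the third bound follows.
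\end{proof}

The next lemma excludes mass at the unstable equilibrium $x_0$. There $\mathcal B$ may be negative in the unstable direction, and the uncertainty principle takes the place of ellipticity.

\begin{lemma}\label{le:G}
Assume (G) and bounded energy, and fix $\tau>0$. Then $\bar\mu=(\tau n)^{-1}\int_0^{\tau n}\mu_t\,dt$ satisfies $\bar\mu(\dist(\cdot,\Gamma))\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\mathcal E=\Gamma\cup\{x_0\}$. We show that
\begin{equation}\label{eq:conc}
\bar\mu(\dist(\cdot,\mathcal E)^2)\le K/n .
\end{equation}
By \eqref{eq:Ayp}, the derivative of $\frac12|y|^2+U+\frac12Mp^2$ along $F$ is
\[
-(\kappa+\gamma)|y|^2-2\gamma Mp^2+(1+M\beta)\,p\,A\cdot y .
\]
Take $M=1/|\beta|$, or $M$ large if $\beta=0$. If $\beta\le0$, this form in $(y,p)$ is negative definite for $A$ in a given bounded set. If $\beta>0$, it is negative definite when $|A|^2<2\gamma(\kappa+\gamma)/\beta$. Condition (G) says exactly that this includes $|A|\le|g|d/(2\kappa)$. So, for small $\epsilon>0$, the form is negative definite on a neighborhood of
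\[
\mathcal K=\{|s|\le d+\epsilon,\ |A|\le|g|(d+3\epsilon)/(2\kappa)\}.
\]
The derivative of $y\cdot\nabla U$ is $-|\nabla U|^2+O(|y|^2+(|y|+|p|)|\nabla U|)$. Adding a small multiple of it, we obtain a function $W_1$ such that, near $\mathcal K$,
\[
\dot W_1\le-c\big(|y|^2+p^2+|\nabla U|^2\big)\le-c'\dist(\cdot,\mathcal E)^2 .
\]
Next, on $\Omega$ the derivative of $|s|^2$ is at most $-2\gamma(|s|^2-d^2)$, and that of $|A|^2$ is at most $-|A|(2\kappa|A|-|g||s|)$. Choose smooth functions $h_1(|s|^2)$ and $h_2(|A|^2)$ that vanish on the respective ranges defining $\mathcal K$ and have positive derivative beyond them, with $h_2$ affine at infinity. Where $|s|\le d+2\epsilon$, both decrease along $F$. Elsewhere $\dot h_1\le-c$ and $\dot h_2\le K-c|A|^2$. For large $M_1$, the function $h=M_1h_1+h_2$ therefore satisfies $\dot h\le0$ on $\Omega$, and $\dot h\le-c(1+|A|^2)$ outside any given neighborhood of $\mathcal K$.

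Truncate $W_1$ smoothly outside a neighborhood of $\mathcal K$, and add a large multiple of $h$. The result $\mathcal W$ has bounded second and third derivatives, and $\dot{\mathcal W}\le-c\dist(\cdot,\mathcal E)^2$ on $\Omega$. Integrating Theorem \ref{th:dynkin} in time gives \eqref{eq:conc}.

\emph{Step 2.} Let $\Lambda>0$ solve $(\Lambda+\kappa)(\Lambda+\gamma)=g^2d$. Put $\zeta=\gamma+\Lambda$ and $z=\sqrt n(\zeta A+gS)$. Then
\[
\dot z=\Lambda z+\sqrt n\,g^2(D-d)A ,
\]
and $|z|\ge c\sqrt n$ near $\Gamma$. Pass to a subsequence along which the law of $z$ under $\bar\mu$ converges vaguely to a measure $\vartheta$. By \eqref{eq:conc}, $\vartheta$ has a finite second moment, and its mass $m$ is the limit of the mass of $\bar\mu$ near $x_0$. We must show that $m=0$.

Apply Theorem \ref{th:dynkin} to $\phi(z)$, with $\phi\in C_c^\infty(\mathbb C)$, and average over time. On the support of $\phi(z)$ we have $|x-x_0|\le K\dist(x,\mathcal E)$. So \eqref{eq:bzeta} and \eqref{eq:conc} give
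\[
\int\big(\Lambda z\cdot\nabla\phi+\tfrac14b_\zeta(d)\Delta\phi\big)\,d\vartheta=0 .
\]
The Fourier transform of $\vartheta$ solves the corresponding first order equation. Hence
\[
\hat\vartheta(k)=m\exp\big(b_\zeta(d)|k|^2/(8\Lambda)\big).
\]
On the other hand, $\Op(e^{\ii k\cdot z})$ is a tensor product. Its field factor is $e^{-\zeta^2|k|^2/8}$ times a unitary. Each atomic factor is $1-3|k'|^2/(2n)+\ii k'\cdot\sigma/\sqrt n+O(n^{-3/2})$, with $|k'|=|gk|/2$, and so has norm $1-|k'|^2/n+O(n^{-3/2})$. Therefore
\[
\|\Op(e^{\ii k\cdot z})\|\longrightarrow\exp\big(-(\zeta^2+2g^2)|k|^2/8\big).
\]
Test against $e^{\ii k\cdot z-\epsilon|z|^2}$, written as a Fourier integral, and let $n\to\infty$ and then $\epsilon\to0$. This shows that $|\hat\vartheta(k)|\le\exp(-(\zeta^2+2g^2)|k|^2/8)$. But
\[
b_\zeta(d)+\Lambda(\zeta^2+2g^2)=\kappa\zeta^2+\gamma g^2>0 .
\]
Letting $|k|\to\infty$ gives $m=0$.
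\end{proof}

\begin{proof}[Proof of (c)]
Under (T), use Lemma \ref{le:T}, which also makes the law of $\xi$ tight. Under (G), Lemma \ref{le:G} provides times $u_n\le\tau n$ with $\mu_{u_n}(\dist(\cdot,\Gamma))\to0$. Apply Lemma \ref{le:L} from time $u_n$.
\end{proof}

In the rest of this section we use slow time, and write $\mu^\tau=\mu_{\tau T_n}$. The initial sequence is prepared, and $\tau$ ranges over a bounded interval.

We first compare the dynamics with a heat flow. Under (L), define near $\Gamma$ the asymptotic phase
\[
\Theta=\arg Z+\int_0^\infty\frac d{dt}\arg Z\,dt ,
\]
where the integral is taken along the solution of \eqref{eq:MB}. By \eqref{eq:Z} the integrand equals $(g^2D-\kappa\gamma)\Im(A\bar y)/|Z|^2$. It is rotation invariant and vanishes to second order on $\Gamma$. All spatial derivatives of the quotient flow decay exponentially. Hence $\Theta$ is smooth, $\dot\Theta=0$, and $\Theta=\arg Z+O(w)$. The function $\mathcal B\Theta$ is rotation invariant and odd under $(A,S)\mapsto(\bar A,\bar S)$, so it vanishes on $\Gamma$. Since $|Z|=(\kappa+\gamma)r$ on $\Gamma$, \eqref{eq:bzeta} shows that $\mathcal B[\phi(\Theta)]=\mathcal D\phi''(\Theta)$ there.

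Fix a cutoff $\chi$. Under (L) put $[\phi]=\chi\,\phi(\Theta)$ and $\mathcal A_0=\mathcal A$. Under (T) put $[\phi]=\phi(\xi)$ and $\mathcal A_0=\mathsf b\Delta$. Then
\begin{multline}\label{eq:heat}
\Big|\frac d{d\tau}\mu^\tau([\phi])-\mu^\tau([\mathcal A_0\phi])\Big|\\\le k_0(\tau)\|\phi\|_\infty+k_1(\tau)\|\phi\|_{C^1}+T_n^{-1/2}k_2(\tau)\|\phi\|_{C^2}+KT_n^{-1}\|\phi\|_{C^3},
\end{multline}
where $\int k_0\,d\tau\to0$ and $\int(k_1+k_2)\,d\tau\le K$. Under (L) this follows from Theorem \ref{th:dynkin} and Lemma \ref{le:L}, with
\[
k_0=n\mu^\tau(\dot\chi),\qquad k_1=0,\qquad k_2=K\big(n\mu^\tau(w1_\Gamma)\big)^{1/2}.
\]
Under (T) it holds with $k_0=0$, $k_1=K(1+n\mu^\tau(\mathsf e))^{1/2}$ and $k_2=K$. Indeed, $\sqrt n|\dot\xi|\le Kn^{3/4}(|D-d|+n^{-1/2})|A|$ by \eqref{eq:Z}, and $\mu^\tau(|x-x_0|^2)\le Kn^{-1/2}$ by Lemma \ref{le:T}.

\begin{proof}[Proof of (a)]
The concentration required of a prepared sequence follows from Lemmas \ref{le:T} and \ref{le:L}. Under (L), $\Theta=\xi$ on $\Gamma$. By \eqref{eq:heat}, the laws of $\xi$ are asymptotically equicontinuous in $\tau$, and every limit solves the heat equation with initial value $\nu$.

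Under (T), let $\phi\in C_c^\infty(\mathbb C)$, and take the corrected test function
\[
f=\phi(\xi)+\frac{p}{2\gamma(\kappa+\gamma)}\,\xi\cdot\nabla\phi(\xi).
\]
Put $Y=(n\mathsf e)^{1/2}$. On the support of $f$ in $\Omega$, the variables $\xi$, $A$, $y$, $p$ are bounded. There we also have $Y\le K\sqrt n$, $|y|+|p|\le Kn^{-1/2}Y$, and $n^{1/4}A=\xi+O(n^{-1/4}Y)$. Write $\mathsf r$ for any term bounded by $Kn^{-1/4}(1+Y^2)$. By \eqref{eq:Ayp} and \eqref{eq:Z},
\[
\sqrt n\,\dot\xi=\frac{1}{\kappa+\gamma}\Big(\sqrt n\,p+\kappa\gamma\lambda-\frac{2\kappa g^2}\gamma|\xi|^2\Big)\xi+\mathsf r,\qquad\sqrt n\,\dot p=-2\gamma\sqrt n\,p+\mathsf r,
\]
and $\sqrt n\,p\,\dot\xi=\mathsf r$. The terms containing $\sqrt n\,p$ cancel in $\sqrt n\,\dot f$. By \eqref{eq:bzeta}, $n^{-1/2}\mathcal Bf=\mathsf b\Delta\phi+\mathsf r$. Hence $\sqrt n\,\mathcal Gf=\mathcal A\phi(\xi)+\mathsf r$.

By Lemma \ref{le:T}, $\int\mu^\tau(Y^2)\,d\tau\le K$, and $\mu^\tau(|f-\phi(\xi)|)\to0$ uniformly in $\tau$. The remainder in Theorem \ref{th:dynkin} contributes $O(n^{-3/4})$. So the laws of $\xi$ are tight and asymptotically equicontinuous, and every limit is a probability solution of the forward equation for $\mathcal A$. The diffusion does not explode and its martingale problem is well posed. Such a solution is therefore unique \cite[Section 4.9]{EK}, and equals $\nu P_\tau$.
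\end{proof}

\begin{proof}[Proof of (b)]
Measuring $\xi$ contracts the trace norm. So the lower bound follows from (a) and the lower semicontinuity of the total variation norm.

For the upper bound, let $O$ be self-adjoint with $\|O\|\le1$. All estimates below are uniform in $O$. Fix $0<\epsilon'<\epsilon<\min\{1,\tau/3\}$, and let $I=[\tau-2\epsilon,\tau-\epsilon]$. For $\upsilon\in I$, put
\[
f_\upsilon=f_{O_{(\tau-\upsilon)T_n}},\qquad\phi_\upsilon(\xi)=f_\upsilon(x(\xi)),\qquad\phi_{\upsilon,u}=e^{(u+1/T_n)\mathcal A_0}\phi_\upsilon .
\]
These functions are bounded by $1$, and $\|\phi_{\upsilon,u}\|_{C^k}\le K(u+1/T_n)^{-k/2}$ for $u\le1$.

By Lemmas \ref{le:T} and \ref{le:L}, $\mu^\upsilon(\dist(\cdot,\mathcal Z))\to0$ uniformly on $I$. Letting $n\to\infty$ and then $T\to\infty$ in \eqref{eq:red1} gives
\[
\tr\rho^n_{\tau T_n}O=\mu^\upsilon(f_\upsilon)+o(1).
\]
In the same way, \eqref{eq:red2} shows that $\nabla f_\upsilon=o(\sqrt n)$ at distance $o(1)$ from $\mathcal Z$. Fix $L$, and consider the points $x$ with $|x-x(\xi(x))|\le Ln^{-1/2}$ and, under (T), $|\xi(x)|\le L$. On this set $f_\upsilon-[\phi_{\upsilon,0}]=o(1)$, because the smoothing length $T_n^{-1/2}$ in $\xi$ corresponds to the length $n^{-1/2}$ in $x$. By Lemmas \ref{le:T} and \ref{le:L}, the average over $\upsilon\in I$ of the probability of its complement is at most $K_\epsilon/L^2+o(1)$. Thus
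\[
\tr\rho^n_{\tau T_n}O=\frac1\epsilon\int_I\mu^\upsilon([\phi_{\upsilon,0}])\,d\upsilon+o(1).
\]

Now differentiate $\mu^{\upsilon-u}([\phi_{\upsilon,u}])$ in $u\in[0,\epsilon']$, and use \eqref{eq:heat}. Integrate the error first in $\upsilon$ and then in $u$. Its average over $I$ is at most
\[
K_\epsilon\big(o(1)+\sqrt{\epsilon'}+T_n^{-1/2}\log T_n\big).
\]
For fixed $\epsilon'$ the functions $\phi_{\upsilon,\epsilon'}$ are uniformly bounded and uniformly Lipschitz. So (a) and dominated convergence give
\[
\tr\rho^n_{\tau T_n}O=\frac1\epsilon\int_I(\nu P_{\upsilon-\epsilon'})(\phi_{\upsilon,\epsilon'})\,d\upsilon+O(K_\epsilon\sqrt{\epsilon'})+o(1).
\]
The same formula holds for $\tilde\rho^n$, with the same functions $\phi_{\upsilon,\epsilon'}$. Subtracting, we get
\[
\limsup_n\big\|\rho^n_{\tau T_n}-\tilde\rho^n_{\tau T_n}\big\|_1\le\sup_{\tau-3\epsilon\le\upsilon\le\tau}\|(\nu-\tilde\nu)P_\upsilon\|+K_\epsilon\sqrt{\epsilon'} .
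\]
Let $\epsilon'\to0$ and then $\epsilon\to0$. Since $\upsilon\mapsto(\nu-\tilde\nu)P_\upsilon$ is norm continuous for $\upsilon>0$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{th:spec}}\label{pf:spec}

\begin{lemma}\label{le:weight}
For states $\rho,\tilde\rho$ with bounded energy and $t\ge\kappa^{-1}\log n$,
\[
\|\rho_t-\tilde\rho_t\|_V\le K\|\rho_t-\tilde\rho_t\|_1+Kn^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $h$ be smooth and convex, zero on $[0,9g^2/\kappa^2]$, and affine and increasing at infinity. Then $\mathcal Gh(|A|^2)\le-\kappa h(|A|^2)+K/n$, so $\mu_t(h(|A|^2))\le K/n$. By Jensen's inequality, $\Op(h(|A|^2))\ge h(N/n)$. If $\Pi$ is the projection onto $\{N\le Mn\}$, with $M$ large and fixed, it follows that $\tr\rho_tV(1-\Pi)\le K/n$. By the Cauchy--Schwarz inequality, $\|\rho_t-\Pi\rho_t\Pi\|_V\le Kn^{-1/2}$. The same holds for $\tilde\rho_t$, and $V\Pi$ is bounded by $1+M$.
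\end{proof}

An element of the unit ball of $\mathfrak X_n$ is a combination, with coefficients $\pm1$ and $\pm\ii$, of four positive elements of that ball. So operator norms on $\mathfrak X_n$ may be estimated on states.

\emph{Regimes (T) and (G).} Let $\mathfrak M$ be the space of complex measures in the variable $\xi$. Since $P_\tau$ has a bounded continuous kernel, it maps probabilities to a tight family with uniformly bounded moments. By Scheff\'e's lemma it turns weak convergence of probabilities into norm convergence. Hence $P_\tau$ is compact on $\mathfrak M$. As it factors through $L^2(\pi)$, its nonzero eigenvalues are the numbers $e^{-\lambda_k\tau}$.

Fix $\tau>0$, and let $U_n=\cT_{\star4\tau T_n}$. Write $\nu[\eta]$ for the image of $\mu_\eta$ under $\xi$. Define uniformly bounded maps $\mathcal J_n:\mathfrak X_n\to\mathfrak M$ and $\mathcal I_n:\mathfrak M\to\mathfrak X_n$ by
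\[
\mathcal J_n\eta=\nu[\cT_{\star\tau T_n}\eta]\,P_\tau,\qquad\mathcal I_n\nu=\cT_{\star\tau T_n}\int\Sigma_{x(\xi)}\,(\nu P_\tau)(d\xi).
\]
We claim that
\begin{equation}\label{eq:factor}
\|U_n-\mathcal I_n\mathcal J_n\|\to0,\qquad\|\mathcal J_n\mathcal I_n-P_{4\tau}\|\to0 .
\end{equation}
It is enough to test these on sequences, and we may pass to subsequences.

Let $\rho^n$ be states, and $E_n=\tr\rho^nV$. If $E_n\ge e^{\kappa\tau T_n/2}$, then both $U_n\rho^n$ and $\mathcal I_n\mathcal J_n\rho^n$ have norm $o(E_n)$, by \eqref{eq:energy}. Otherwise the energy is bounded at time $\tau T_n/2$. By Theorem \ref{th:diff}(c), we may then assume that $\rho^n_{\tau T_n}$ is prepared with some limit $\nu$. The two sequences
\[
\rho^n_{3\tau T_n}\qquad\text{and}\qquad\int\Sigma_{x(\xi)}\,\big(\nu[\rho^n_{\tau T_n}]P_{2\tau}\big)(d\xi)
\]
are both prepared with limit $\nu P_{2\tau}$. After a further time $\tau T_n$ they become $U_n\rho^n$ and $\mathcal I_n\mathcal J_n\rho^n$. Theorem \ref{th:diff}(b) and Lemma \ref{le:weight} give the first limit in \eqref{eq:factor}.

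For the second, let $\nu_n$ be probabilities. We may assume that $\nu_nP_\tau$ converges weakly to some $\nu$. Then $\int\Sigma_{x(\xi)}(\nu_nP_\tau)(d\xi)$ is prepared with limit $\nu$. By Theorem \ref{th:diff}(a), both $\mathcal J_n\mathcal I_n\nu_n$ and $\nu_nP_{4\tau}$ converge in norm to $\nu P_{3\tau}$. This proves \eqref{eq:factor}.

For $z\ne0$,
\[
(z-\mathcal I_n\mathcal J_n)^{-1}=z^{-1}\big(1+\mathcal I_n(z-\mathcal J_n\mathcal I_n)^{-1}\mathcal J_n\big),
\]
and $\mathcal I_n\mathcal J_n$ and $\mathcal J_n\mathcal I_n$ have the same nonzero spectrum, with the same multiplicities. By \eqref{eq:factor}, on each compact set that avoids $0$ and the spectrum of $P_{4\tau}$, the resolvent of $U_n$ exists for large $n$ and is uniformly bounded. Moreover the Riesz projections of $U_n$ and $P_{4\tau}$ around each $e^{-4\lambda_i\tau}$ have the same rank for large $n$. Thus the spectrum of $U_n$ in $\{|z|\ge e^{-4M\tau}\}$ consists of $k+1$ eigenvalues, which converge to $e^{-4\lambda_i\tau}$, $0\le i\le k$.

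The corresponding spectral subspace and its complement are invariant under the semigroup. On the complement the growth bound is less than $-M/T_n$. So the spectrum of $T_n\cL_\star$ in $\{\Re z\ge-M\}$ consists of $k+1$ eigenvalues $z_{n,i}$. When they are suitably ordered, $\Re z_{n,i}\to-\lambda_i$ and $e^{4\ii\tau\Im z_{n,i}}\to1$. The last limit holds for every $\tau>0$. Integrating it over $\tau\in[1,2]$ shows that $\Im z_{n,i}$ is bounded, and hence tends to $0$.

Since the trace is preserved, the simple eigenvalue of $U_n$ near $1$ equals $1$. Its spectral projection is $\eta\mapsto(\tr\eta)\varrho^n$, where $\varrho^n$ is a stationary state. Integrating $z^m(z-U_n)^{-1}$ over the circle $|z|=e^{-4c\tau}$ gives \eqref{eq:mix}.

\emph{Regime (B).} By \eqref{eq:Wdot} and Theorem \ref{th:dynkin},
\begin{equation}\label{eq:below}
\mu_t(|x-x_0|^2)\le Ke^{-ct}\mu_0(|x-x_0|^2)+K/n .
\end{equation}
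If $\tr\rho V\le n$, the right-hand side is $O(1/n)$ after a time $O(\log n)$. From that time on, apply Theorem \ref{th:reduce} with $T=c_1\log n$, where $c_1$ is small. By \eqref{eq:red1} and \eqref{eq:red2}, the expectation of $O$ at a time $t=K_1\log n$ differs by $O(n^{-c})$ from the number $f(x_0)$, which does not depend on $\rho$. With Lemma \ref{le:weight} we get
\[
\|\rho_t-\cT_{\star t}\Sigma_{x_0}\|_V\le Kn^{-c}\tr\rho V .
\]
For $\tr\rho V>n$ the same bound, with $c\le1$, follows from \eqref{eq:energy}. So $\cT_{\star t}$ has norm at most $Kn^{-c}$ on the traceless elements of $\mathfrak X_n$. Iteration yields a stationary state $\varrho^n$ and the stated estimate. \qed

\subsection{Proof of Theorem \ref{th:stat}}\label{pf:stat}

Section \ref{pf:spec} provides a stationary state $\varrho^n$ that attracts all states of finite energy. These are dense, and $\cT_{\star t}$ contracts the trace norm. So $\varrho^n$ attracts every state, and it is unique. In particular it is invariant under rotations and permutations. Put $\mu=\mu_{\varrho^n}$. By \eqref{eq:energy}, $\mu(|A|^4)\le K$.

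The law of $n|A|^2$ under $\mu$ is the mixture of the Gamma laws with shape $\mathsf N_n+1$ and unit scale. So the two variables can be coupled in such a way that $n|A|^2-\mathsf N_n$ has conditional mean $1$ and conditional variance $\mathsf N_n+1$.

Under (T) or (G), Theorem \ref{th:diff}(a) and (c) show that every subsequential limit of the law of $\xi$ is invariant for $P_\tau$. It therefore equals $\pi$.

Under (T), $\pi$ has the density in the statement, read as a function of $I=|\xi|^2$. By \eqref{eq:LyapT}, $\mu(\mathsf e)\le K/n$. Hence $n^{1/4}A-\xi\to0$ in $L^2(\mu)$. Also $\sqrt n|A|^2\le K\sqrt n(|S|^2+|y|^2)$ is uniformly integrable. This proves the second assertion.

Under (G), $\mu$ converges weakly to the uniform law on $\Gamma$, and $|A|^2$ is uniformly integrable. Permutation invariance gives
\[
\tr\varrho^n\sigma_1^{b_1}\cdots\sigma_k^{b_k}=\mu(s_{b_1}\cdots s_{b_k})+O(1/n),
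\]
and the third assertion follows.

Under (B), $\mu(|x-x_0|^2)\le K/n$ by \eqref{eq:below}. Apply Theorem \ref{th:dynkin} to test functions of $(A',S')=\sqrt n(A,S)$. Every limit law of $(A',S')$ is stationary for the operator whose drift is that of \eqref{eq:MB} with $D=d$, and whose second order part is the first line of $\mathcal B$ with $D=d$. This drift is linear and stable. Solving the equation for the Fourier transform along its characteristics shows that the limit is a centered, rotation invariant Gaussian law. The moments $m_1=\mathbb E|A'|^2$, $m_2=\mathbb E|S'|^2$ and $m_3=\mathbb E\,A'\cdot S'$ satisfy
\[
\kappa m_1=gm_3+\kappa,\qquad2\gamma m_2=2gdm_3+3\gamma,\qquad(\kappa+\gamma)m_3=g\big(m_2+dm_1-1-\tfrac d2\big).
\]
Hence $m_1=1+\bar m$. For $u>0$,
\[
\mathbb E(1+u)^{-\mathsf N_n-1}=\mu(e^{-un|A|^2})\longrightarrow\big(1+u(1+\bar m)\big)^{-1}.
\]
This identifies the limit as the geometric law with mean $\bar m$. \qed

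\subsection{Proof of Theorem \ref{th:line}}\label{pf:line}

Write
\[
\hat A\varrho^n=\frac14\sum_{k=0}^3\ii^k\eta_k,\qquad\eta_k=(\hat A+\ii^k)\varrho^n(\hat A+\ii^k)^* .
\]
Since $\mu_{\varrho^n}(|A|^4)\le K$, the positive operators $\eta_k$ have bounded energy, and $\tr\eta_k\to r^2+1$. By \eqref{eq:antiwick},
\[
\mu_{\eta_k}(f)=\mu_{\varrho^n}(|A+\ii^k|^2f)+O(1/n),\qquad f\in C_c^\infty .
\]
After normalization, $\eta_k$ is therefore prepared, with limit proportional to $|re^{\ii\xi}+\ii^k|^2\,d\xi$. By Theorem \ref{th:diff}(a) and the energy bound,
\[
\tr\big(\hat A^*\,\cT_{\star n\tau}\eta_k\big)\longrightarrow e^{-\mathcal D\tau}\int_0^{2\pi}re^{-\ii\xi}\,|re^{\ii\xi}+\ii^k|^2\,\frac{d\xi}{2\pi}.
\]
Summing over $k$ with the coefficients $\ii^k/4$ gives $r^2e^{-\mathcal D\tau}$. Since $\tr\varrho^nN/n\to r^2$, we obtain $G_n(n\tau)\to e^{-\mathcal D\tau}$.

Finally, $\tr\hat A\varrho^n=0$ by rotation invariance, and $|\tr\hat A^*\eta|\le K\|\eta\|_V$ for all $\eta$. So \eqref{eq:mix} gives $|G_n(n\tau)|\le Ke^{-c\tau}$. By dominated convergence, $G_n(n\,\cdot)$ converges in $L^1(0,\infty)$. Its Fourier transform therefore converges uniformly. \qed

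\end{document}
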